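\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\YY}{\mathscr{Y}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\tX}{\widetilde{X}}
\renewcommand{\H}{{\rm{H}}}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\title{Non-archimedean Inoue surfaces}
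\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Motivation}
Our subject is the existence of proper non-archimedean analytic spaces that are very far from algebraic. Conrad and Temkin \cite{CT} proved that an \'etale equivalence relation with closed diagonal has a quotient among Berkovich spaces. They used this to analytify separated algebraic spaces, one aim being to show that Moishezon spaces behave over a non-archimedean field as they do over $\C$. One would like to know whether the agreement with complex geometry persists for proper spaces that are not Moishezon.

Proper curves are projective, so the first test is in dimension 2. Ueno \cite{Ue} began the classification of proper rigid surfaces, and Mitsui \cite{Mi} carried it out in algebraic dimensions 1 and 2. In algebraic dimension 0 the familiar examples, such as tori and Hopf surfaces \cite{Vo}, are defined by the same formulas as over $\C$.

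One class of complex surfaces cannot be imitated in this way. Inoue \cite{In} (and independently Bombieri) found compact surfaces with $b_1=1$ and $b_2=0$ that contain no curves. They are quotients of $\mathbf{H}\times\C$, with $\mathbf{H}$ the upper half-plane, by solvable groups of affine maps. By a theorem of Bogomolov \cite{Bo}, whose proof was completed in \cite{LYZ} and \cite{Tel}, a complex surface of class VII with $b_2=0$ is either a Hopf surface or one of Inoue's surfaces. (The classification for $b_2>0$ has recently been announced in \cite{GSS}.) Inoue's construction requires discrete groups of translations, and the affine line over a non-archimedean field of characteristic 0 has no nontrivial properly discontinuous group of this kind. We therefore define the non-archimedean analogue by its properties.

By a {\em surface} we mean a smooth proper geometrically connected analytic space of dimension 2. We write $h^{i,j}=\dim \H^j(X,\Omega^i_X)$, $b_n=\sum_{i+j=n}h^{i,j}$, and $\omega_X=\Omega^2_X$. For compact complex surfaces the $b_n$ are the usual Betti numbers.

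\begin{definition}
A surface $X$ over a non-archimedean field $k$ is of {\em class} VII if $b_1=1$ and $\H^0(X,\omega_X^m)=0$ for all $m\ge1$. It is an {\em Inoue surface} if in addition $b_2=0$ and $X$ contains no curve over any analytic extension of $k$.
\end{definition}

To our knowledge, no example was known over any non-archimedean field.

\subsection{Results}
Our first main result settles the existence question in characteristic 0 (see Theorems \ref{inoue} and \ref{none}).

\begin{theorem}\label{main}
Let $k$ be a non-archimedean field of characteristic $0$. An Inoue surface exists over $k$ if and only if the residue field of $k$ has positive characteristic.
\end{theorem}

The examples come from elliptic curves over finite fields, by a construction that applies in every dimension.

\begin{theorem}\label{abel}
Let $A$ be an abelian variety of dimension $g\ge1$ over a finite field $\F_q$ of characteristic $p$, with $A$ ordinary if $p=2$. There is a smooth proper geometrically connected analytic space $S(A)$ of dimension $2g$ over $W(\F_q)[1/p]$, canonically attached to $A$, with the following properties.
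\begin{enumerate}
\item For $\ell\ne p$, the space $\H^i(S(A)_{\C_p},\Q_\ell)$ has dimension $1$ for $i=0,1,4g-1,4g$ and vanishes for all other $i$.
\item For fixed $q$, the space $S(A)_{\C_p}$ determines the isogeny class of $A$ over $\F_q$.
\item If $g=1$ then $S(A)$ is an Inoue surface, and all cohomology groups of its tangent bundle vanish.
\end{enumerate}
\end{theorem}

Every complex Inoue surface carries a holomorphic foliation; producing this foliation is the content of Bogomolov's theorem. Its fundamental group is moreover polycyclic. Both facts fail $p$-adically.

\begin{theorem}\label{exotic}
\begin{enumerate}
\item For $p\equiv3\bmod4$ there is an Inoue surface over $\C_p$ whose tangent bundle has no coherent subsheaf of rank $1$.
\item If $E$ is an ordinary elliptic curve then the profinite \'etale fundamental group of $S(E)_{\C_p}$ is not virtually solvable.
\item For odd $p$ there are Inoue surfaces over $\C_p$ that have a nowhere vanishing vector field and whose underlying topological space has fundamental group $\Z[1/p]\rtimes p^{\Z}$.
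\end{enumerate}
\end{theorem}

The surfaces $S(E)$ play the role of Inoue's surfaces $S_M$. Those in (3), which are built from the $p$-adic Gamma function, play the role of his surfaces $S^{(+)}$. We do not classify $p$-adic Inoue surfaces, and we do not treat ground fields of characteristic $p$.

\subsection{Strategy of proof}
Lift $A$ to a formal abelian scheme and let $G$ be the generic fiber of its formal universal vector extension, a bundle of closed balls over the lift. Verschiebung lifts to an endomorphism $\alpha$ of $G$, which turns out to embed $G$ into its own interior. The picture is that of Smale's solenoid map, which winds a solid torus several times inside itself. We remove the attractor $\bigcap\alpha^n(G)$ and divide by $\alpha$ to get $S(A)$.

The map $\alpha$ is not new. It is Frobenius pullback on line bundles with connection, and Deligne \cite[2.18--2.20]{De} used its contracting behavior to count fixed points; see also \cite{Kats}, and \cite{Lef} for higher rank. Its injectivity is an instance of Frobenius descent in the sense of Christol--Dwork and Berthelot, which is used in a similar way in \cite{EG}. Making a compact manifold out of a contraction goes back to Hopf and to Kato \cite{Kato}. Our contribution here is to form the quotient of the complement of the attractor and to determine its geometry.

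In residue characteristic 0 we approximate a semistable formal model by a degeneration of complex surfaces, whose smooth fibers must be Inoue surfaces by Bogomolov's theorem. We then contradict the existence of a limit mixed Hodge structure on a twisted cohomology group. Remark \ref{why} explains how the $p$-adic examples escape this obstruction.

\subsection{Overview of paper}
In \S\ref{quotsec} we collect what is needed about quotients and Euler characteristics. In \S\ref{abelsec} we construct $S(A)$ and prove parts (1) and (2) of Theorem \ref{abel}. Part (3) and Theorem \ref{exotic} are proved in \S\ref{surfsec}. The non-existence theorem occupies \S\ref{zerosec}, which is independent of \S\S\ref{quotsec}--\ref{surfsec}.

\subsection{Conventions}
Non-archimedean fields are complete and nontrivially valued, and $|p|=1/p$ in mixed characteristic. Analytic spaces are Hausdorff strictly analytic spaces in the sense of \cite{Ber93}; in particular, smooth spaces have no boundary. The letter $C$ denotes an arbitrary algebraically closed analytic extension of the ground field. Special and generic fibers of formal schemes are indicated by subscripts $s$ and $\eta$. We use Kiehl's finiteness theorem and Serre duality \cite{vdP} freely.

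\section{Quotients by contractions}\label{quotsec}

In this section $K$ is a finite extension of $\Q_p$.

\subsection{A criterion for properness}\label{critsec}
By \cite[Thm.~1.2.2]{CT}, an \'etale equivalence relation $R\rightrightarrows Y$ has a separated quotient when $R\to Y\times Y$ is a closed immersion, and the quotient is good and strictly analytic if $Y$ is. We need the following case. Let a discrete group act on a smooth separated $Y$, freely on geometric points, and suppose that each compact set meets only finitely many of its translates. The graphs of the group elements are then closed, disjoint and locally finite in $Y\times Y$. Hence the quotient exists and is separated. It is smooth, having $Y$ as an \'etale cover, so it is proper if it is compact.

Let $V$ be smooth and separated over $K$, and let $f:V\to V$ be an open immersion. Put
$$\tX=\varinjlim(V\xrightarrow{f}V\xrightarrow{f}\cdots),$$
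and identify $V$ with the first term. Then $f$ extends to an automorphism $\gamma$ of $\tX$, and $\tX$ is the increasing union of the open subspaces $\gamma^{-n}V$. In particular $\tX$ is smooth and separated.

\begin{lemma}\label{quot}
Assume that each compact subset of $V$ is disjoint from $f^n(V)$ for large $n$, and that $f(V)-f^2(V)$ lies in a compact subset of $V$. Then $X=\tX/\gamma^{\Z}$ exists and is smooth and proper, and $\tX\to X$ is a topological covering.
\end{lemma}

\begin{proof}
A compact set in $\tX$ has a translate in $V$, so by the first hypothesis it meets only finitely many of its translates. The stabilizer of a point is therefore a finite subgroup of $\Z$, hence trivial. It remains to prove that $X$ is compact. For $x\in\tX$, the set of $n$ with $\gamma^nx\in f(V)$ is non-empty, and it is bounded below by the first hypothesis. Its least element satisfies $\gamma^nx\in f(V)-f^2(V)$. Thus a compact set meets every orbit.
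\end{proof}

\begin{example}\label{contr}
Let $U$ be smooth and separated, and let $f:U\to U$ be an open immersion whose image lies in a compact set $T$. The {\em attractor}
$$\Sigma=\bigcap_n f^n(U)=\bigcap_n f^n(T)$$
is compact, and the sets $f^n(U)$ form a base of its neighborhoods. Injectivity of $f$ gives $f^{-1}(\Sigma)=\Sigma=f(\Sigma)$. Lemma \ref{quot} applies to $V=U-\Sigma$, since $f(V)-f^2(V)$ lies in the compact subset $T-f^2(U)$ of $V$.
\end{example}

\subsection{Euler characteristics}
Let $X$ be as in Lemma \ref{quot}. A finite-dimensional vector space $M$ with an automorphism $\phi$ defines a vector bundle $\mathscr{F}(M,\phi)$ on $X$, whose sections are the $M$-valued functions $s$ on $\tX$ with $s\circ\gamma=\phi\circ s$. We write $L_\lambda$ for this bundle when $\dim M=1$ and $\phi=\lambda$.

\begin{lemma}\label{chi}
\begin{enumerate}
\item For $X$ as above, $\chi(\mathscr{F}(M,\phi))=\dim M\cdot\chi(\OO_X)$.
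\item If $Z'\to Z$ is a finite \'etale Galois cover of proper $K$-analytic spaces with abelian group of order $d$, then $\chi(\OO_{Z'})=d\,\chi(\OO_Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $K$ by a finite extension. In (1) the bundle then has a filtration with quotients of the form $L_\lambda$. These form a family over the connected space $\Gm$, so $\chi(L_\lambda)=\chi(L_1)$.

In (2) the direct image of $\OO_{Z'}$ becomes a sum of $d$ torsion line bundles $L$. Each $L$ extends to a line bundle on some proper flat formal model of $Z$. Computing on the special fiber shows that $\chi(L^n)$ is a polynomial in $n$. It is periodic, hence constant.
\end{proof}

\begin{remark}\label{hodge}
A surface with $\chi(\OO)=\chi(\Omega^1)=0$ and $h^{1,0}=h^{2,0}=0$ has $b_1=1$ and $b_2=0$. Indeed, Serre duality gives $h^{0,2}=h^{1,2}=0$, so $h^{0,1}=1$ and $h^{1,1}=0$.
\end{remark}

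\section{The space attached to an abelian variety}\label{abelsec}

Let $A$ be as in Theorem \ref{abel}. Put $q=p^e$, $W=W(\F_q)$ and $K=W[1/p]$, and let $\sigma$ be the Frobenius automorphism of $W$. Let $P_A$ be the common characteristic polynomial of the $q$-Frobenius and the $q$-Verschiebung of $A$. Its complex roots have absolute value $q^{1/2}$.

\subsection{Verschiebung on the universal vector extension}\label{versec}
Choose a formal abelian scheme $\mathscr{A}$ over $W$ lifting $A$, taking the Serre--Tate canonical lift if $p=2$. Let
$$0\to\VV\to\GG\to\mathscr{A}\to0$$
be its universal vector extension in the category of $p$-adic formal schemes. Thus $\VV$ is the $p$-adic completion of $\mathbf{G}_a^g$.

For odd $p$, every homomorphism between the special fibers of two formal abelian schemes over $W$ induces a homomorphism between their universal vector extensions \cite[Ch.~II,~\S1]{MM}. This lifts the evident map in characteristic $p$, is compatible with composition and base change, and is the evident map when the given homomorphism lifts. On the Lie algebra
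$$M={\rm{Lie}}(\GG)=\H^1_{\rm{cris}}(A^\vee/W)$$
it is given by crystalline functoriality. In particular $\GG$ is canonically independent of $\mathscr{A}$, and the Verschiebung $v:A^{(p)}\to A$ induces a homomorphism $\varphi:\GG^\sigma\to\GG$. For $p=2$ the \'etale isogeny $v$ lifts to the canonical lifts, and we let $\varphi$ be the induced map. In both cases put
$$\alpha=\varphi\circ\varphi^\sigma\circ\cdots\circ\varphi^{\sigma^{e-1}}:\GG\to\GG.$$
The characteristic polynomial of $d\alpha$ on $M$ is $P_A$, so $d\alpha$ and $d\varphi$ are invertible over $K$.

\begin{lemma}\label{inj}
The map $\varphi_s$ is the projection $\GG^\sigma_s\to A^{(p)}$ followed by a closed immersion $\iota:A^{(p)}\to\GG_s$. If $R$ is the valuation ring of $C$ then $\varphi$ and $\alpha$ are injective on $R$-points.
\end{lemma}

\begin{proof}
View $\GG_s$ as the group of translation-invariant line bundles with integrable connection on $A^\vee$. Then $\varphi_s$ is pullback along the relative Frobenius $F$ of $A^\vee$. The pullback of $(L,\nabla)$ is $F^*L$ with its canonical connection. This does not depend on $\nabla$, and by Cartier descent it determines $L$ over any base. Hence $\varphi_s$ factors through a monomorphism $\iota$ of algebraic groups, which is necessarily a closed immersion.

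Let $x\in\GG^\sigma(R)$ satisfy $\varphi(x)=0$. By the first part, its image in $\mathscr{A}^\sigma(R)$ is zero modulo $p$. If $p=2$, this image lies in the \'etale kernel of the lift of $v$, so it is zero. Then $x$ lies in $\VV^\sigma(R)$, where $\varphi$ is linear and injective, and so $x=0$.

Suppose $p$ is odd. The logarithm identifies $\ker(\GG(R)\to\GG(R/p))$ with $pM\otimes R$, and likewise for $\GG^\sigma$, compatibly with homomorphisms. Identify $\VV^\sigma$ with its Lie algebra, a direct summand of $M^\sigma$. Write $x=w+y$ with $w\in\VV^\sigma(R)$ and $y\equiv0\bmod p$. We have $\varphi(w)\equiv0\bmod p$ and
$$p\log\varphi(w)=\log\varphi(pw)=d\varphi(pw).$$
Therefore $0=\log\varphi(x)=d\varphi(w+\log y)$, so $w=-\log y$. It follows that $w\equiv0\bmod p$ and $\log x=w+\log y=0$, whence $x=0$.

The same argument applies to each $\varphi^{\sigma^i}$, which gives the assertion for $\alpha$.
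\end{proof}

Let $G=\GG_\eta$, a compact analytic group. Let $B=\iota(A^{(p)})\subseteq\GG_s$, and let $U\subseteq G$ be the subgroup of points whose reduction lies in $B$. The affine bundle $\GG\to\mathscr{A}$ is open in a $\mathbf{P}^g$-bundle $\mathscr{P}\to\mathscr{A}$. Since $B$ is proper, it is closed in $\mathscr{P}_s$. Thus $U$ is open in the smooth proper space $\mathscr{P}_\eta$, so it is smooth and separated.

The map $\alpha_s$ factors through $B$, so the compact set $\alpha(G)$ lies in $U$. The map $\alpha:U\to U$ has invertible differential, so it is \'etale. It is injective on geometric points by Lemma \ref{inj}, and hence is an open immersion. We are therefore in the situation of Example \ref{contr}.

\begin{definition}
The space $S(A)$ is the quotient $X=\tX/\gamma^\Z$ attached to $V=U-\Sigma$ and $\alpha$, where $\Sigma=\bigcap\alpha^n(U)=\bigcap\alpha^n(G)$.
\end{definition}

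This is smooth and proper of dimension $2g$, and it depends only on $A$. The invariant vector fields of $G$ trivialize the tangent bundle of $V$. They extend to $\tX$ because $d\alpha$ is invertible on $M_K$, so
\begin{equation}\label{tangent}
T_X\simeq\mathscr{F}(M_K,d\alpha).
\end{equation}

\subsection{\'Etale cohomology}
We now extend the ground field to $C$ and fix $\ell\ne p$. The groups below do not depend on $C$ \cite[\S7.6]{Ber93}, and we omit Tate twists.

\begin{theorem}\label{coh}
There are exact sequences
\begin{equation}\label{ses}
0\to\H^{i-1}(A_{\overline{\F}_q},\Q_\ell)\to\H^i_c(\tX,\Q_\ell)\to\H^{4g-i}(A_{\overline{\F}_q},\Q_\ell)^\vee\to0
\end{equation}
on which $\gamma_!$ acts through the inverse of $q$-Verschiebung on the left and through its transpose on the right. The space $\tX$ is connected, and Theorem {\rm{\ref{abel}(1)}} holds.
\end{theorem}

\begin{proof}
Take coefficients $\Lambda=\Z/\ell^m$ at first. In a smooth formal scheme, the tube of a subscheme has the same cohomology as the subscheme \cite[Cor.~3.7]{Ber96}. Thus $\H^i(U)=\H^i(B_{\overline{\F}_q})$, compatibly with $\alpha$. The projection $B\to A$ is an isogeny intertwining $\alpha|_B$ with $q$-Verschiebung. In particular $\alpha|_B$ is an isogeny of $p$-power degree, so $\alpha^*$ is bijective on $\H^i(U)$. By Poincar\'e duality \cite[\S7.3]{Ber93}, $\H^i_c(U)$ is dual to $\H^{4g-i}(U)$, and extension by zero $\alpha_!$ is the transpose of $\alpha^*$.

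The cohomology $\H^i(\Sigma)$ of the germ $(U,\Sigma)$ is $\varinjlim\H^i(\alpha^nU)$ \cite[4.3.5]{Ber93}. The transition maps are bijective, so $\H^i(\Sigma)=\H^i(U)$. Consider the exact sequence
$$\cdots\to\H^i_c(V)\to\H^i_c(U)\to\H^i(\Sigma)\to\cdots.$$
It is equivariant for $\alpha_!$ on the first two terms and $(\alpha^*)^{-1}$ on the third. Hence $\H^i_c(V)$ is finite and $\alpha_!$ is bijective on it, which gives $\H^i_c(\tX)=\H^i_c(V)$.

For the covering $\pi:\tX\to X$, the map $\gamma_!-1$ is injective on the sheaf $\pi_!\Lambda$, with cokernel $\Lambda$. This yields an exact sequence
\begin{equation}\label{wang}
\cdots\to\H^i_c(\tX)\xrightarrow{\gamma_!-1}\H^i_c(\tX)\to\H^i(X)\to\H^{i+1}_c(\tX)\to\cdots.
\end{equation}
All these groups are finite, so both sequences remain exact when we pass to the limit over $m$ and invert $\ell$.

The eigenvalues on $\H^i_c(U)$ have complex absolute value $q^{(4g-i)/2}$, and those on $\H^i(\Sigma)$ have absolute value $q^{-i/2}$. The map between these spaces is therefore zero, and (\ref{ses}) follows. For $i=4g$ it shows that $\tX$ is connected. It also shows that the eigenvalue 1 occurs in $\H^i_c(\tX)$ exactly for $i=1$ and $i=4g$, each time with multiplicity 1. Now apply (\ref{wang}).
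\end{proof}

\begin{corollary}
For fixed $q$, the space $S(A)_C$ determines $A$ up to isogeny.
\end{corollary}

\begin{proof}
Since $\H^1(X,\Q_\ell)$ has dimension 1, the only connected infinite cyclic topological covering of $X$ is $\tX$. Hence $X$ determines $\gamma$ up to inversion. By (\ref{ses}), the eigenvalues of $\gamma_!$ on $\H^{4g-1}_c(\tX,\Q_\ell)$ are the roots of $P_A$, together with $q^{-1}$ if $g=1$. Only one of $\gamma_!^{\pm1}$ has eigenvalues of absolute value $q^{1/2}$, and these recover $P_A$. By Tate's theorem \cite{Tate}, $P_A$ determines the isogeny class.
\end{proof}

\section{Inoue surfaces in mixed characteristic}\label{surfsec}

In \S\S\ref{exsec}--\ref{depsec} we take $A=E$ to be an elliptic curve. We write $\EE$ for its lift and keep the rest of the notation of \S\ref{abelsec}, so $X=S(E)$. Put $X_m=\tX/\gamma^{m\Z}$.

\subsection{Existence result}\label{exsec}
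We shall cut $\tX$ into compact pieces along domains that no curve coming from $X$ can meet.

Let $\psi$ be a local function on $\GG$ lifting a local equation of the divisor $B\subseteq\GG_s$. The function $\rho=\max(|p|,|\psi|)$ does not depend on $\psi$, so it is a continuous function on $G$. We have $U=\{\rho<1\}$ and $\alpha(G)\subseteq\{\rho=|p|\}$. Choose $\varpi\in C$ with $|p|<|\varpi|<1$ and put
$$N=\{\rho=|\varpi|\}\subseteq V_C.$$
Locally adjoining an invertible variable $z$ with $\varpi z=\psi$ gives a formal model $\mathfrak{N}$ of $N$. It is smooth, because $\psi$ is part of a system of \'etale coordinates along $B$. Replacing $\psi$ by $u\psi+pw$, with $u$ a unit, replaces the reduction of $z$ by that of $uz$. Thus $\mathfrak{N}_s$ is the complement of the zero section in the normal bundle of $B$. Since $B$ is a subgroup, we obtain
$$\mathfrak{N}_s\simeq B\times\Gm$$
over the residue field of $C$. In particular $N$ is connected.

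\begin{lemma}\label{key}
The space $G_C$ contains no proper curve. If $L$ is a line bundle on $N$ whose class in $\H^2(N,\Z_\ell(1))$ is torsion, then every nonzero section of $L$ is nowhere vanishing.
\end{lemma}

\begin{proof}
Let $Z\to G_C$ be a map from a smooth proper connected curve. The class of the universal extension is a nonzero element of $\H^1(\EE_C,\OO)$, and its pullback to $Z$ vanishes. In characteristic 0, pullback along a finite map of curves is injective on $\H^1(\OO)$, by the trace. Hence $Z\to\EE_C$ is constant. So $Z$ maps to a disc, and the map is constant.

Since $\mathfrak{N}$ is smooth, $L$ extends to a line bundle $\mathscr{L}$ on $\mathfrak{N}$ \cite[Lemma~6.2.4]{Lu}, and $\H^2(\mathfrak{N}_s,\mu_{\ell^m})=\H^2(N,\mu_{\ell^m})$ \cite[Cor.~5.4]{Ber94}. The class of $\mathscr{L}_s$ is therefore torsion, so $\mathscr{L}_s$ has degree 0 on every curve $B\times\{c\}$.

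Scale a nonzero section of $L$ so that it extends to $\mathscr{L}$ with nonzero reduction. On each $B\times\{c\}$ the reduction vanishes either everywhere or nowhere, so its zero locus is a finite union of such curves. The zero scheme of the section in $\mathfrak{N}$ is thus a proper formal scheme. Its generic fiber is either empty or a proper curve in $G_C$, and the latter is impossible.
\end{proof}

\begin{theorem}\label{inoue}
The surface $X=S(E)$ is an Inoue surface, and $\H^i(X,T_X)=0$ for all $i$. Each $X_m$ is also an Inoue surface.
\end{theorem}

\begin{proof}
We first exclude curves. Suppose $D\subseteq X_C$ is a curve, and let $\widetilde{D}$ be its preimage in $\tX_C$. By Theorem \ref{coh}, the class of $\OO(D)$ is torsion. Lemma \ref{key} then shows that $\widetilde{D}$ misses $N$, and hence misses every $\gamma^nN$. Put
$$P_n=\gamma^n(\{\rho<|\varpi|\}-\Sigma),\qquad P'_n=P_n\cup\gamma^nN.$$
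The sets $P_n$ are open in $\tX_C$ and the sets $P'_n$ are closed. We have $P'_{n+1}\subseteq P_n$, and the $P_n$ have union $\tX_C$ and empty intersection. A connected component $Z$ of $\widetilde{D}$ either lies in $P_n$ or is disjoint from it. After translating $Z$ we may therefore assume
$$Z\subseteq P'_0-P_1=\{\rho\le|\varpi|\}-\alpha(\{\rho<|\varpi|\}).$$
This is a compact subset of $V_C$. Thus $Z$ is a proper curve in $G_C$, contrary to Lemma \ref{key}.

Next let $u$ be an analytic function on $\tX_C$, and choose $x\in N(C)$. By Lemma \ref{key}, the function $u-u(x)$ vanishes on $N$. Since $\tX_C$ is smooth and connected, $u$ is constant. Consequently $\H^0(X,\mathscr{F}(M',\phi))=\ker(\phi-1)$ for every pair $(M',\phi)$. The eigenvalues of $d\alpha$ have complex absolute value $q^{1/2}$, so (\ref{tangent}) shows that the bundles
$$\Omega^1_X,\qquad T_X,\qquad\Omega^1_X\otimes\omega_X,\qquad\omega_X^a\quad(a\ne0)$$
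have no nonzero sections.

We claim that $\chi(\OO_X)=0$. Fix $n>1$ prime to $p$. Multiplication by $n$ is finite \'etale on $\GG$, and after a finite extension of $K$ its kernel $H$ is constant of order $n^2$. The reduction of $H$ is $B[n]$, so $[n]:U\to U$ is an $H$-torsor. The injective homomorphism $\alpha$ permutes $H$. Hence $H\subseteq\Sigma$, and $[n]^{-1}(\alpha^iU)=\alpha^iU$ for all $i$. It follows that $[n]$ induces an $H$-torsor $\tX\to\tX$ commuting with $\gamma$. If $\alpha^m$ is trivial on $H$, this descends to an $H$-torsor $X_m\to X_m$. Lemma \ref{chi} gives $\chi(\OO_{X_m})=n^2\chi(\OO_{X_m})$ and $\chi(\OO_{X_m})=m\chi(\OO_X)$, which proves the claim.

Lemma \ref{chi} now gives $\chi(\Omega^1_X)=\chi(T_X)=0$. By Remark \ref{hodge}, $X$ is an Inoue surface. The group $\H^2(X,T_X)$ is dual to $\H^0(X,\Omega^1_X\otimes\omega_X)=0$, so all cohomology of $T_X$ vanishes. The finite cover $X_m$ has no curves, and the rest of the argument applies to it with $\alpha^m$ in place of $\alpha$.
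\end{proof}

For every $p$ there is an ordinary elliptic curve over $\F_p$. Hence Inoue surfaces exist over $\Q_p$, and so over each of its analytic extensions. This is the existence half of Theorem \ref{main}.

\subsection{Foliations and fundamental groups}\label{depsec}

\begin{example}
We prove Theorem \ref{exotic}(1). Let $p\equiv3\bmod4$, and let $\EE$ be the curve $y^2=x^3-x$ over $\Z_p$. Over $\Z_p[i]$ it has the automorphism $j(x,y)=(-x,iy)$, with $j^2=-1$. The Verschiebung of the supersingular reduction $E$ has square $-p$ and anticommutes with $j$. By the functoriality recalled in \S\ref{versec}, we have $\alpha^2=-p$ and $\alpha j=j^{-1}\alpha$ on $\GG$.

It follows that $j$ preserves $B$, $U$ and $\Sigma$, and that $\langle j\rangle\rtimes\gamma^\Z$ acts on $\tX$. This action is free on geometric points. Indeed, an element outside $\langle j\rangle$ has a power equal to a nontrivial power of $\gamma$. A nontrivial element of $\langle j\rangle$ has $-1$ as a power, and we saw above that the 2-torsion of $G$ lies in $\Sigma$.

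The element $\gamma^2$ is central, so we obtain a free action of a dihedral group of order 8 on $X_2$. By \S\ref{critsec} the quotient $X'$ is a surface. It has no curves, and its Hodge numbers and plurigenera are at most those of $X_2$. Applying Lemma \ref{chi}(2) twice gives $\chi(\OO_{X'})=0$, so $h^{0,1}(X')=1$. Hence $X'$ is an Inoue surface.

A rank-1 subsheaf of the tangent bundle of $X'_C$ pulls back to a subsheaf of $T_{X_2}=L_{-p}\otimes M$. It thereby defines a meromorphic map $(X_2)_C\to\mathbf{P}(M_C)$, which is constant because there are no curves. The resulting line in $M_C$ is stable under both $d\alpha$ and $dj$. This is impossible, since these automorphisms anticommute.
\end{example}

For the next result, let $\Omega=\mathbf{A}^1-\Q_p$ be Drinfeld's half-plane over $\C_p$, and let $D$ be the quaternion division algebra over $\Q_p$. The Drinfeld tower modulo $p^\Z$ is a compatible system of torsors $\mathscr{M}_n\to\Omega$ under the finite quotients of the profinite group $D^\times/p^\Z$. These torsors are equivariant for a continuous action of ${\rm{GL}}_2(\Q_p)$. The monodromy group of the tower is the group ${\rm{SL}}_1(D)$ of elements of reduced norm 1; see \cite[Thm.~0.20]{BZ} or \cite{Tay}. This $p$-adic Lie group has simple Lie algebra, so the following implies Theorem \ref{exotic}(2).

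\begin{theorem}
If $E$ is ordinary, there is a continuous homomorphism $\pi_1^{\text{\rm\'et}}(X_{\C_p})\to D^\times/p^\Z$ whose image contains ${\rm{SL}}_1(D)$.
\end{theorem}

\begin{proof}
We work over $\C_p$ and take $\EE$ to be the canonical lift. The $q$-Verschiebung lifts to an \'etale isogeny $\nu:\EE\to\EE$. The limit $\EE_\infty=\varprojlim_\nu\EE$ is an extension of $\EE$ by a group isomorphic to $\Z_p$. The map $\nu$ is an automorphism of $\EE_\infty$, and it acts on this $\Z_p$ by an element $u$ with $|u|=|q|$.

Push this extension out along the map from $\Z_p$ to the $p$-adic completion of $\mathbf{G}_a$. The class of the pushout generates $\H^1(\EE,\OO)$, because on the geometric special fiber the Artin--Schreier sequence embeds $\H^1(\Z/p)$ in $\H^1(\OO)$. Hence the pushout is $\GG$. The only endomorphism of $\GG$ covering $\nu$ is $\alpha$, so $\alpha$ is induced by $(t,x)\mapsto(ut,\nu x)$.

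On generic fibers we obtain a pro-\'etale $\Z_p$-torsor $\mathbf{B}\times\EE_{\infty,\eta}\to G$, where $\mathbf{B}$ is the closed unit disc and $a\cdot(t,x)=(t+a,x-a)$. The preimage of $\alpha^n(G)$ is defined by $t\in\Z_p+u^n\mathbf{B}$, and that of $U$ by ${\rm{dist}}(t,\Z_p)<1$. The preimage of $V$ is therefore $\Omega^+\times\EE_{\infty,\eta}$, where
$$\Omega^+=\{t:0<{\rm{dist}}(t,\Z_p)<1\}\subseteq\Omega.$$

Pull $\mathscr{M}_n$ back along the coordinate $t$. The unipotent matrices with entry in $\Z_p$ provide a descent datum, which is effective for finite \'etale covers \cite[Prop.~9.7, Lemma~15.6]{Sch}. We obtain a torsor on $V$, and the matrix ${\rm{diag}}(u,1)$ identifies it with its pullback by $\alpha$. It therefore extends to a $\gamma$-equivariant torsor on $\tX$ and descends to $X$. These torsors define the required homomorphism.

The map $s:\Omega^+\to V$ given by $t\mapsto(t,0)$ satisfies $s(ut)=\alpha s(t)$. It thus extends to a map from $\Omega=\bigcup u^{-n}\Omega^+$ to $\tX$. By construction our torsors pull back along this map to the $\mathscr{M}_n$, so their monodromy group contains ${\rm{SL}}_1(D)$.
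\end{proof}

\subsection{A second family}
Let $p$ be odd, and let $K$ be a finite extension of $\Q_p$ containing an element $\pi$ with $\pi^{p-1}=-p$. On $p\Z_p$, Morita's Gamma function $\Gamma_p(x)$ is given by a power series that converges for $|x|<p^{-1/p-1/(p-1)}$ \cite[Ch.~VII]{Ro}. Hence $\theta(t)=\Gamma_p(pt)$ is analytic on a disc $\mathbf{D}=\{|t|<r\}$ with $1<r<p$. The functional equations of $\Gamma_p$ give
$$\theta(t)\theta(-t)=1,\qquad\theta(t+1)=-(pt+1)\cdots(pt+p-1)\,\theta(t).$$
Fix $c\in K^\times$, and define two self-maps of $Y=(\mathbf{D}-\Z_p)\times\Gm$ by
$$\tau(t,z)=(t+1,\,tz/\pi),\qquad F(t,z)=(pt,\,c\,\theta(t)z).$$
The first is an automorphism and the second is an open immersion. Since $p/\pi^p=-1/\pi$, the second functional equation says precisely that
\begin{equation}\label{bs}
F\circ\tau=\tau^p\circ F.
\end{equation}

Put $\delta(t)={\rm{dist}}(t,\Z_p)$ and
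$$h(t)=\int_{\Z_p}\log\max(1,\delta(t)/|x|)\,dx,$$
where $dx$ is the Haar probability measure. Both functions are positive, continuous and $\tau$-invariant on $Y$. Since $r<p$, we have $\delta(pt)=\delta(t)/p$ and $h(pt)=h(t)/p$. If $x_0\in\Z_p$ is nearest to $t$ then $|t+x|=\max(\delta(t),|x_0+x|)$ for all $x\in\Z_p$. Also $\int_{\Z_p}\log|x|\,dx=\log|\pi|$. It follows that
\begin{equation}\label{green}
\log\big|\pi^{-p^n}t(t+1)\cdots(t+p^n-1)\big|=p^nh(t)\qquad\text{when }\delta(t)>p^{-n}.
\end{equation}
In other words, $\tau^{p^n}$ adds $p^nh(t)$ to $\log|z|$ on this region.

Consequently $\tau$ acts freely and properly discontinuously, the quotient $V=Y/\tau^\Z$ is smooth and separated, and $\delta:V\to(0,r)$ is topologically proper. The region $\{\delta<r/p\}$ in $Y$ is the disjoint union of the sets $\tau^iF(Y)$ for $0\le i<p$. By (\ref{bs}), $F$ therefore induces an isomorphism $f$ from $V$ onto the region $\{\delta<r/p\}$ in $V$. Lemma \ref{quot} applies and gives a surface $S_c=\tX/\gamma^\Z$. The function $h$ extends to $\tX$, with $h\circ\gamma=h/p$.

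\begin{theorem}
The surface $S_c$ is an Inoue surface. It has the properties in Theorem {\rm{\ref{exotic}(3)}}.
\end{theorem}

\begin{proof}
The vector field $z\partial_z$ is invariant under $\tau$ and $F$, so it descends to $S_c$. The space $Y_C$ retracts onto the product of a tree and a line, so $V_C$ has topological fundamental group $\Z$. By (\ref{bs}), $f$ acts on this group as multiplication by $p$. Hence the fundamental groups of $\tX_C$ and $(S_c)_C$ are $\Z[1/p]$ and $\Z[1/p]\rtimes p^\Z$.

To exclude curves we use the following fact about subharmonic functions in the sense of \cite{Th}. Let $Z'$ be a smooth proper connected curve over $C$, or a connected infinite cyclic topological covering of one. Then a continuous subharmonic function $Z'\to[-\infty,\infty)$ that is bounded above is constant. Indeed, its restriction to the preimage of any skeleton is subharmonic. That graph is compact or has a cocompact action of $\Z$, so it is recurrent and the restriction is constant. The union of all such graphs is dense.

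Let $Z\to(S_c)_C$ be a map from a smooth proper connected curve. By (\ref{green}), $h$ is harmonic on each component of the pullback of $\tX$ to $Z$. It is positive, hence constant there. Since $h\circ\gamma=h/p$, such a component has trivial stabilizer, so the map lifts to $\tX_C$. After translation it lands in $V_C$. On a component $Z'$ of $Z\times_VY$ the function $t$ is bounded. Applying the fact above to $\log|t-t_0|$, with $t_0$ a value of $t$, shows that $t$ is constant. Thus $Z'$ has trivial stabilizer in $\tau^\Z$. It is therefore proper, so $z$ is constant on it too. Hence the map from $Z$ is constant.

An analytic function on $V_C$ is bounded on each curve $\{t\}\times\Gm$, since this curve maps into a fiber of $\delta$. The function thus depends only on $t$. It is invariant under $t\mapsto t+p^n$ for all $n$, so it is constant. Hence $L_\lambda$ has no nonzero section for $\lambda\ne1$. The form $dt$ and the field $z\partial_z$ give an exact sequence
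$$0\to L_{1/p}\to\Omega^1\to\OO\to0.$$
So $\omega\simeq L_{1/p}$, and all plurigenera vanish.

A global 1-form pulls back to $a(t,z)\,dt+b\,dz/z$ with $b$ constant. Let $a_0(t)$ be the coefficient of $z^0$ in $a$. Invariance under $\tau$ gives $a_0(t+1)-a_0(t)=-b/t$. Taking residues on the annulus $1<|t|<r$ yields $b=0$. The form is then a section of $L_{1/p}$, so it vanishes.

Finally, after adjoining the $n$th roots of unity, let $\mu_n$ act on $Y$ by scaling $z$. This commutes with $\tau$ and $F$. The induced action on $S_c$ is free, because nontrivial powers of $\gamma$ change $h$ and nontrivial powers of $\tau$ change $t$. By \S\ref{critsec} and Lemma \ref{chi}, $\chi(\OO)$ is divisible by $n$. As $n$ is arbitrary, $\chi(\OO)=0$, and then $\chi(\Omega^1)=0$. We conclude by Remark \ref{hodge}.
\end{proof}

\section{Residue characteristic zero}\label{zerosec}

We now prove the non-existence half of Theorem \ref{main}, beginning with its complex-analytic core.

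\subsection{Degenerations of complex Inoue surfaces}
We need the following features of the three families in \cite{In}. Each surface is $(\mathbf{H}\times\C)/\Gamma$ with $\Gamma=\Gamma_0\rtimes g_0^\Z$. In coordinates $(w,z)$, the group $\Gamma_0$ preserves $dw$ and $dw\wedge dz$, while
$$g_0^*dw=\lambda\,dw,\qquad g_0^*(dw\wedge dz)=\mu^{-1}\,dw\wedge dz.$$
Here $\lambda>1$ is a real algebraic number and $\mu$ is a Galois conjugate of $\lambda$. The characteristic polynomial of $g_0^*$ on $\H^1(\Gamma_0,\Q)$ is the minimal polynomial of $\lambda$. (It is cubic for $S_M$, where $\mu$ is non-real. It is quadratic for $S^{(\pm)}$, where $\mu=\pm1/\lambda$.) Finally, $h^{0,1}=1$.

\begin{theorem}\label{degen}
Let $\XX\to\Delta$ be a proper map from a complex $3$-fold to a disc, with $\XX$ smooth. Suppose the central fiber $Y$ is a reduced divisor with simple normal crossings and projective components. Then the fibers $\XX_t$ with $t\ne0$ cannot all be Inoue surfaces.
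\end{theorem}

\begin{proof}
Suppose they are, and shrink $\Delta$ so that $\XX$ retracts onto $Y$. Steenbrink's complex of nearby cycles is a cohomological mixed Hodge complex on $Y$; see \cite{St} and \cite[Thm.~11.22]{PS}. Its weight-graded pieces are sums of shifted and twisted constant sheaves on intersections of components of $Y$.

Let $\LL$ be a $\Q$-local system on $\XX$ that is constant on each component of $Y$. Tensoring with $\LL$ replaces each of these constant sheaves by a sum of copies of itself, so the result is again a cohomological mixed Hodge complex. Hence $\H^1(\XX_t,\LL)$ carries a mixed Hodge structure, functorial in $\LL$, with $F^2=0$ and
\begin{equation}\label{grf}
{\rm{gr}}^0_F=\H^1(Y,\OO_Y\otimes\LL),\qquad{\rm{gr}}^1_F=\H^0(Y,\Omega^1_{\XX/\Delta}(\log Y)|_Y\otimes\LL).
\end{equation}

First take $\LL=\Q$. The space $\H^1(\XX_t,\Q)$ has dimension 1, and ${\rm{gr}}^0_F\ne0$ by semicontinuity. So it has weight 0, which means that it comes from the dual complex of $Y$. The map $\pi_1(\XX_t)\to\pi_1(Y)$ is surjective, as $Y$ is reduced. Hence the character $\epsilon:\Gamma\to\Z$ with $\epsilon(g_0)=1$ factors through $\pi_1(\XX)$, and it is trivial on each component of $Y$. There are only finitely many possibilities for $(\epsilon,\lambda,\mu)$, so we can fix one that occurs for a sequence of $t$ tending to 0.

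Now let $\LL$ be the rank-1 local system over the field $\Q(\lambda)$ whose sections transform under $g\in\Gamma$ by $\lambda^{\epsilon(g)}$. It extends to $\XX$ and is constant on each component of $Y$. Since $\lambda\ne1$, the space $H=\H^1(\XX_t,\LL)$ is the $\lambda$-eigenspace of $g_0^*$ in $\H^1(\Gamma_0,\Q(\lambda))$. It thus has dimension 1 over $\Q(\lambda)$. This field preserves the weight filtration, so $H$ is pure. Moreover, $H\otimes_\Q\C$ is a sum of lines $H_\xi$ indexed by the conjugates $\xi$ of $\lambda$, and each line has a single Hodge type. Write $\LL_\xi$ for the corresponding summand of $\LL\otimes_\Q\C$.

On $\XX_t$ the form $dw$ is a nonzero section of $\Omega^1\otimes\LL_\lambda$. By semicontinuity and (\ref{grf}), ${\rm{gr}}^1_FH_\lambda\ne0$. Since $\lambda$ is real, $H_\lambda$ is stable under complex conjugation, so it has type $(1,1)$. Thus $H$ has weight 2. As $F^2H=0$, Hodge symmetry gives ${\rm{gr}}^0_FH=0$.

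On the other hand, multiplication by $dw\wedge dz$ identifies $\OO\otimes\LL_\mu$ with the canonical bundle of $\XX_t$, whose $\H^1$ has dimension $h^{0,1}=1$. By semicontinuity and (\ref{grf}), ${\rm{gr}}^0_FH_\mu\ne0$. This is a contradiction.
\end{proof}

\begin{remark}\label{why}
For Inoue's $S_M$, the deck transformation of the infinite cyclic covering has eigenvalues $\lambda,\mu,\overline{\mu}$ on $\H^1$, with product 1. A degeneration would force these Galois conjugates to have different weights. For $S(E)$, the corresponding eigenvalues are $q^{-1}$ and the two roots of $P_E$, by (\ref{ses}). Their product is again 1, but the cubic polynomial now factors over $\Q$. This can happen because the eigenvalues need only be units away from $p$.
\end{remark}

\subsection{Reduction to the complex case}

\begin{theorem}\label{none}
There is no Inoue surface over a non-archimedean field of residue characteristic $0$.
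\end{theorem}

\begin{proof}
On an Inoue surface, a nonzero section of $\omega^{-m}$ with $m>0$ would have no zeros, so its inverse would be a section of $\omega^m$. It therefore suffices to show that no surface $X$ over such a field $k$ satisfies
\begin{equation}\label{num}
b_1=1,\qquad b_2=0,\qquad\H^0(X,\omega_X^m)=0\ \text{ for all }m\ne0.
\end{equation}
These conditions, and geometric connectedness, depend only on the dimensions of the cohomology of $\Omega^1$ and of the $\omega^m$ for $m\in\Z$. We call this countable list of numbers the {\em invariants}. It is unchanged by extension of the ground field. Suppose $X$ satisfies (\ref{num}).

We first reduce to $k=\C((t))$. We may assume that $k$ is algebraically closed. Lifting its residue field $\kappa$ and choosing a pseudo-uniformizer gives an embedding $\kappa((t))\subseteq k$. A theorem of Conrad and Gabber \cite[Prop.~13.15, Cor.~13.16]{BMS} says that a smooth proper space over $k$ is the fiber, at a $k$-point, of a smooth proper family defined over any complete discretely valued subfield with the same residue field. We may take the base of this family to be affinoid, with algebra $R$. Dividing by the kernel of $R\to k$, we may assume $R\subseteq k$.

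The invariants of $X$ are then the generic invariants of the family, and each can jump only on the zero locus of a nonzero element of $R$. By Noether normalization and Baire's theorem, some classical point avoids these countably many loci. Passing to the fiber there, we may assume that $k$ is finite over $\kappa((t))$.

After a further finite extension, $X$ has a proper strictly semistable formal model $\mathfrak{X}$. This follows from resolution for formal schemes \cite[\S4]{Tem} and the toroidal construction of \cite{KKMS}. The ground field is again of the form $\kappa((t))$. The model is specified by countably many coefficients, so it is defined over $\kappa_0[[t]]$ for a countable algebraically closed $\kappa_0\subseteq\kappa$. Embedding $\kappa_0$ in $\C$ completes the reduction.

Let $Y=\mathfrak{X}_s$. Its components are smooth proper algebraic surfaces, so they are projective. Let $\YY\to(S,0)$ be a versal deformation of the compact complex space $Y^{\rm{an}}$ \cite{Gr}. The formal deformation $\mathfrak{X}$ is induced by a local homomorphism $\widehat{c}:\OO_{S,0}\to\C[[t]]$. Replace $S$ by a small irreducible representative of the germ defined by $\ker\widehat{c}$. Then $\widehat{c}$ is injective.

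The fibers of $\YY\to S$ are reduced local complete intersections. Hence $\Omega^1_{\YY/S}$ and the powers of the relative dualizing sheaf are flat over $S$ and commute with base change. Near 0, the cohomology of each is computed, compatibly with base change, by a bounded complex of finite free modules. By GAGA modulo each $t^n$, the base change of this complex along $\widehat{c}$ computes the corresponding cohomology of $\mathfrak{X}$. Since $\OO_{S,0}$ embeds in $\C((t))$, its generic cohomology ranks are those of $X$. So the fibers of $\YY$ have the invariants of $X$ outside a countable union of nowhere dense analytic subsets of $S$.

By Artin approximation \cite{Ar}, there is a convergent arc $c:\Delta\to S$ that agrees with $\widehat{c}$ modulo $t^2$. Put $\XX=c^*\YY$. The tangent spaces of $\XX$ along $Y$ depend only on $\XX$ modulo $t^2$, so they have dimension 3. After shrinking $\Delta$, the space $\XX$ is therefore smooth, and so are its fibers over $t\ne0$. In particular, the Zariski-open set $S^\circ\subseteq S$ of smooth fibers is non-empty. It is connected because $S$ is irreducible.

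A very general fiber over $S^\circ$ is a complex surface satisfying (\ref{num}). By Bogomolov's theorem it is a Hopf surface or an Inoue surface. A Hopf surface has a finite \'etale cover that is the quotient of $\C^2-\{0\}$ by a map $(x,y)\mapsto(ax,by)$ or $(x,y)\mapsto(b^nx+y^n,by)$. This cover has the anticanonical section $xy\,\partial_x\wedge\partial_y$ or $y^{n+1}\partial_x\wedge\partial_y$ respectively, whose norm violates (\ref{num}). The very general fiber is thus an Inoue surface.

Betti numbers, fundamental groups and plurigenera of complex surfaces are deformation invariants \cite{Ii}. So every fiber over $S^\circ$ is of class VII, has $b_2=0$, and has a fundamental group that is not virtually cyclic. All these fibers are therefore Inoue surfaces. The family $\XX\to\Delta$ now contradicts Theorem \ref{degen}.
\end{proof}

\end{document}
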